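\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Asymptotic stability of solitary waves for the cubic nonlinear Dirac equation in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The explicit solitary waves of the one-dimensional nonlinear Dirac equation with cubic Soler nonlinearity (the massive Gross--Neveu model) are a standard benchmark for time-splitting methods, but their nonlinear stability has been open since the 1970s. We prove that every such wave with frequency $7/11<\omega<1$, in units of the mass, is asymptotically stable. This range contains the nonrelativistic regime. The perturbations are small, smooth and localized, and neither a symmetry nor a spectral hypothesis is assumed. The solution stays close in $L^2$ to a nearby solitary wave, which may move and may carry two frequencies, and converges to it uniformly at the rate $t^{-1/2}$. The radiation undergoes modified scattering.
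\end{abstract}

\section{Introduction}

We consider the nonlinear Dirac equation (NLDE) in one dimension with the Soler nonlinearity and without external potentials,
\begin{equation}\label{eq:phys}
i\p_t\Phi=\Big(-\frac i\eps\sigma_1\p_x+\frac1{\eps^2}\sigma_3\Big)\Phi+\lambda_1(\Phi^*\sigma_3\Phi)\sigma_3\Phi,\qquad \Phi(t,x)\in\mathbb C^2 .
\end{equation}
Here $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, $1/\eps$ is the scaled speed of light, and $\lambda_1\ne0$. Replacing $\Phi$ by $\sigma_1\overline\Phi$ changes the sign of $\lambda_1$, so let $\lambda_1<0$. The substitution $\Phi=\eps^{-1}|\lambda_1|^{-1/2}\operatorname{diag}(1,i)\,\psi(t/\eps^2,x/\eps)$ gives
\begin{equation}\label{eq:nld}
i\p_t\psi=D\psi+N(\psi),\qquad D=J\p_x+\sigma_3,\quad J=i\sigma_2,\quad N(\psi)=-(\psi^*\sigma_3\psi)\sigma_3\psi .
\end{equation}
This equation has explicit solitary waves $e^{-i\omega t}\phi_\omega(x)$ for $0<\omega<1$ \cite{LKG}. Their stability has been debated at least since \cite{Bog}.

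On the numerical side, Bao, Cai and Yin \cite{BCY} proved that the Lie--Trotter and Strang splittings for \eqref{eq:phys} converge uniformly in $\eps$ on a fixed time interval. Such bounds rest on Gronwall's inequality and do not reach the times at which stability is decided. Computations on those time scales have disagreed. Berkolaiko and Comech \cite{BeC} found no unstable eigenvalue, Shao et al.\ \cite{Shao} observed instabilities with a splitting method, and Lakoba \cite{Lak} traced these to the numerical scheme.

On the analytical side, the energy has infinite Morse index, so the variational theory of orbital stability does not apply. Boussa\"id and Comech \cite{BC19} proved spectral stability for $\omega$ near $1$ and nonlinearities of degree in $(3,5]$. Partial spectral results that include the cubic case are in \cite{ARSV}. Asymptotic stability is known under spectral hypotheses in three dimensions \cite{BCu}, and in one dimension for nonlinearities of higher order, either with a potential \cite{PS} or with symmetric perturbations \cite{CPS}. Orbital stability is known for the integrable Thirring model \cite{CoPS}. We know of no nonlinear stability theorem for \eqref{eq:nld} at any frequency.

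In this paper we prove asymptotic stability for all $7/11<\omega<1$. There are three difficulties.
\begin{itemize}
\item[(i)] The linearized operator has continuous spectrum of both energy signs. We show that the perturbation of the pressure solves a $2\times2$ Schr\"odinger system with a monotone potential, and we exclude eigenvalues and resonances by invariant cones. The reduction is akin to those of \cite{CGNT,Mar} for Schr\"odinger equations.
\item[(ii)] The cubic term is long range. For this we use hyperbolic coordinates, following \cite{LS,CL}.
\item[(iii)] The threshold of the antiparticle channel is embedded in the continuous spectrum. Slow antiparticles scatter off the wave into fast particles, which spoils the usual weighted $L^2$ estimate. We therefore propagate the Lorentz boost of the radiation in a norm of type $\dot H^{-1/2}$ at low frequency, with the help of a normal form \cite{Sha}.
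\end{itemize}
The scheme of modulation and local smoothing comes from the theory of the Schr\"odinger equation \cite{BP,ChP,CG}.

Section 2 states the main result, section 3 treats the linearized equation, section 4 gives the nonlinear argument, and section 5 concludes. We write $\|\cdot\|$ for the $L^2(\R)$ norm, $\langle x\rangle=(1+x^2)^{1/2}$, and $L^p_TX=L^p(0,T;X)$. Constants in $\lesssim$ may depend on the frequency $\omega_0$ of the unperturbed wave, but not on time or on the perturbation. We fix a smooth cutoff $\zeta$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

\section{Asymptotic stability of the solitary waves}

\subsection{Solitary waves and symmetries}
With $\kappa=\sqrt{1-\omega^2}$, the profile is
\[
\phi=\phi_\omega=\frac{\sqrt2\,\kappa}{1+\omega\cosh2\kappa x}\big(\sqrt{1+\omega}\cosh\kappa x,\ \sqrt{1-\omega}\sinh\kappa x\big)^T .
\]
The functions $n_0=\phi^T\phi$, $n_1=\phi^T\sigma_1\phi$ and $s=\phi^T\sigma_3\phi$ satisfy
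\begin{equation}\label{eq:prof}
s=\frac{2\kappa^2}{1+\omega\cosh2\kappa x}\le2(1-\omega),\quad s'=-2\omega n_1,\quad \omega n_0=s-\frac{s^2}2,\quad n_0^2-n_1^2=s^2 .
\end{equation}
Equation \eqref{eq:nld} is invariant under translations and under the Lorentz boosts
\[
\psi^c(t,x)=e^{-\frac12\operatorname{artanh}(c)\sigma_2}\,\psi\Big(\frac{t-cx}{\sqrt{1-c^2}},\frac{x-ct}{\sqrt{1-c^2}}\Big).
\]
It is also invariant under the group $SU(1,1)$ of maps $A\psi=A_1\psi+A_2\cC\psi$, where $\cC\psi=\sigma_1\overline\psi$ and $|A_1|^2-|A_2|^2=1$ \cite{Gal,BC18}. Let $\phi_{\omega,c}$ be the boosted wave at $t=0$. The general solitary wave is
\begin{equation}\label{eq:sol}
A\,e^{-i\omega\sqrt{1-c^2}\,t}\phi_{\omega,c}(x-y-ct).
\end{equation}
The profiles $\Sigma=A\phi_{\omega,c}(\cdot-y)$ form a six-dimensional manifold $\mathcal M$.

The tangent space of $\mathcal M$ at $\phi$ is spanned over $\R$ by the triples $\p_\omega\phi,\ \phi',\ \sigma_1\phi$ and $i\phi,\ i(\omega x\phi+\frac12J\phi),\ i\sigma_1\phi$. The symplectic form $\Omega(f,g)=\im\int f^*g$ vanishes on each triple. It pairs the two triples by a triangular matrix with diagonal $\p_\omega(\kappa/\omega),\ -\frac12\int s,\ 2\kappa/\omega$, so it is nondegenerate on the tangent space. For $\Sigma\in\mathcal M$ with small $c$, let $P_\Sigma$ be the $\Omega$-orthogonal projection onto $T_\Sigma\mathcal M$. The flow linearized along \eqref{eq:sol} preserves $\Omega$ and the tangent spaces, so it intertwines these projections.

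\subsection{The main result}
Data in $H^1$ give global solutions of \eqref{eq:nld} \cite{Huh}, and Schwartz regularity persists by the usual energy estimates.

\begin{theorem}\label{thm:main}
There is an integer $M$ with the following property. For each $\omega_0\in(7/11,1)$ there is $\delta_0>0$ such that, if $\psi(0)$ is a Schwartz function and
\[
\delta:=\|\langle x\rangle^2(\psi(0)-\phi_{\omega_0})\|_{H^{M+1}}\le\delta_0,
\]
then there is a solitary wave $\Sigma_+$ of the form \eqref{eq:sol}, with $(\omega,c,y,A)=(\omega_0,0,0,I)+O(\delta)$, for which
\begin{equation}\label{eq:main}
\|\psi(t)-\Sigma_+(t)\|_{L^2}+\langle t\rangle^{1/2}\|\psi(t)-\Sigma_+(t)\|_{L^\infty}\lesssim\delta,\qquad t\ge0 .
\end{equation}
Moreover, apply to $\psi$ the symmetry that takes $\Sigma_+$ to $e^{-i\omega t}\phi_\omega$, and write $(t,x)=\varrho(\cosh\vartheta,\sinh\vartheta)$. Then there is a function $U_+(\vartheta)=O(\delta)$ such that, with $q_+=U_+^*\sigma_3U_+$,
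\begin{equation}\label{eq:scat}
\psi=e^{-i\omega t}\phi_\omega+\varrho^{-1/2}e^{-\vartheta\sigma_2/2}e^{-i(\varrho-q_+\log\varrho)\sigma_3}U_+(\vartheta)+O(\delta\varrho^{-5/8})
\end{equation}
as $\varrho\to\infty$, locally uniformly in $\vartheta$.
\end{theorem}

\begin{rmk}\rm
The waves of \eqref{eq:phys} with amplitude and width of order one as $\eps\to0$ have $\omega=1-\nu\eps^2$ with $\nu>0$ fixed. The theorem covers them whenever $\nu\eps^2<4/11$. We do not claim that the admissible size of the perturbation is uniform in $\eps$.
\end{rmk}

\begin{rmk}\rm
If $A_2\neq0$, the wave \eqref{eq:sol} oscillates with two frequencies. Such waves are exact solutions arbitrarily close to $e^{-i\omega_0t}\phi_{\omega_0}$, so they must be allowed as limits.
\end{rmk}

\section{Estimates for the linearized equation}

Let $\Sigma_*=e^{-i\omega t}\phi$, and let $N'$ be the real-linear derivative of $N$. In terms of $u=(e^{i\omega t}\eta,e^{-i\omega t}\cC\eta)$, the equation $i\p_t\eta=D\eta+N'(\Sigma_*)\eta$ becomes $i\p_tu=\cL u$, where
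\[
\cL=\cL_0+\mathbf V(x),\qquad\cL_0=\operatorname{diag}(D-\omega,D+\omega),
\]
and $\mathbf V$ decays exponentially. Let $\alpha(E)=\sqrt{1-E^2}$ be the branch with $\re\alpha>0$ for $\im E>0$, extended by continuity to real $E$. For $\im z\ge0$ put
\[
a=\alpha(z+\omega),\qquad b=\alpha(z-\omega).
\]
The points where $ab=0$ are the thresholds. A solution of an ordinary differential system is called \emph{outgoing} if at each end of the line it has the form $\mathbf c_1e^{-a|x|}+\mathbf c_2e^{-b|x|}+o(1)$ with constant vectors $\mathbf c_1,\mathbf c_2$. For second-order systems we require this of the derivative too. Eigenfunctions and threshold resonances are outgoing.

\begin{proposition}\label{prop:spec}
Let $7/11<\omega<1$ and $\im z\ge0$. Every outgoing solution of $\cL u=zu$ lies in the complexified tangent space of $\mathcal M$ at $\phi$.
\end{proposition}

\subsection{Reduction to a Schr\"odinger system}
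With $u=(f+g,\sigma_1(f-g))$, the equation $\cL u=zu$ reads
\begin{equation}\label{eq:fg}
\begin{aligned}
f'&=-(\omega J+(1-s)\sigma_1)f+2(\phi^T\sigma_3f)\sigma_1\phi-zJg,\\
g'&=-(\omega J+(1-s)\sigma_1)g-zJf .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:red}
Let $z\ne0$ and $V=s^2$. There is a matrix function of $x$, with limits at $\pm\infty$, that maps each solution $(f,g)$ of \eqref{eq:fg} to a vector $(v_1,v_2,v_1',v_2')$ satisfying
\begin{equation}\label{eq:red}
\big(-\p_x^2+\kappa^2-\tfrac14V-2z^2\big)v_1=-z^2v_2,\qquad
\big(-\p_x^2+\kappa^2+\tfrac34V\big)v_2=(z^2-4\omega^2)v_1 .
\end{equation}
If $v_1\equiv0$, then either $f=g=0$, or $z=\pm2\omega$ and $f=\mp g$ is a constant multiple of $\sigma_1\phi$.
\end{lemma}

\begin{proof}
Put $f_0=\phi^Tf$, $f_1=\phi^T\sigma_1f$, $f_2=\phi^TJf$, $f_3=\phi^T\sigma_3f$, and define $g_0,\dots,g_3$ likewise. Expansion in the basis $\phi,\sigma_1\phi$ gives
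\begin{equation}\label{eq:fierz}
sf_0=n_0f_3+n_1f_2,\qquad sf_1=n_1f_3+n_0f_2,\qquad n_0g_0=n_1g_1+sg_3 .
\end{equation}
Since $\phi'=-(\omega J+(1-s)\sigma_1)\phi$, we have
\begin{align*}
f_0'&=-2(1-s)f_1+2n_1f_3-zg_2,& f_2'&=2sf_3+zg_0,& f_3'&=-2\omega f_1-zg_1,\\
g_1'&=2\omega g_3-2(1-s)g_0+zf_3,& g_2'&=zf_0,& g_0'&=-2(1-s)g_1-zf_2 .
\end{align*}
Define the linearized pressure $p$ and two auxiliary functions by
\[
p=2\omega f_0-2(1-s)f_3+zg_0,\qquad r=f_2+2\omega g_2/z,\qquad h=f_3/s .
\]
By \eqref{eq:prof} and \eqref{eq:fierz},
\[
p'=-z^2r,\qquad r'=p+2sh,\qquad sh'=-(2-s)f_2-zg_1 .
\]
Differentiating the last identity and using \eqref{eq:fierz} again,
\begin{align*}
sh''&=\frac{2s'}sf_2+z\Big(\frac{s'}sg_1-2\omega g_3\Big)-zsg_0-\big(2s(2-s)+z^2\big)f_3\\
&=-2p-\big(z^2+2s(1-s)\big)sh .
\end{align*}
Let $\ell=-s'/(2s)$, so that $\ell'=s-s^2/2$ and $\ell'+\ell^2=\kappa^2-s^2/4$. For $k=p-2sh-2\ell r$ we find $k'=-2sh'-(z^2+2\ell')r-2\ell p$, and then
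\[
p''+2\ell p'=z^2(k-2p),\qquad k''+2\ell k'=s^2k-(z^2-4\omega^2)p .
\]
These equations are \eqref{eq:red} for $v_1=s^{-1/2}p$ and $v_2=s^{-1/2}k$. The coefficients of the map have limits because $s^{-1/2}\phi$ and $\ell$ do.

If $p\equiv0$, then $r=f_3=0$. The relations $p=0$ and $f_3'=0$ say that $\phi^T$ and $\phi^T\sigma_1$ annihilate $2\omega f+zg$, so this vector vanishes. Now $r=0$ reads $(z^2-4\omega^2)f_2=0$. Finally $f=(f_2/s)\sigma_1\phi$, and $f_2'=-2\omega f_0=s'f_2/s$ shows that $f_2/s$ is constant.
\end{proof}

Setting $v_1=z(w_a+w_b)$ and $v_2=(z-2\omega)w_a+(z+2\omega)w_b$ turns \eqref{eq:red} into a system for $\bw=(w_a,w_b)$:
\begin{equation}\label{eq:w}
\begin{aligned}
w_a''&=(a^2+\tfrac34V)w_a-c_aV(w_a+w_b),& c_a&=\tfrac12+\tfrac z{4\omega},\\
w_b''&=(b^2+\tfrac34V)w_b-c_bV(w_a+w_b),& c_b&=\tfrac12-\tfrac z{4\omega}.
\end{aligned}
\end{equation}

\subsection{Absence of eigenvalues and resonances}
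We shall use two facts about the Birman--Schwinger operators $K(z)$ of \eqref{eq:w} and of $\cL$. Their kernels have the form $W_1(x)e^{-\mathbf a|x-y|}M_\pm(z)W_2(y)$ for $\pm(x-y)>0$. Here $W_1,W_2$ are smooth and decay exponentially, $\mathbf a$ is diagonal with entries $a$ and $b$, and $M_\pm$ is bounded for large $|z|$.

(K1) \emph{For large $|z|$ with $\im z\ge0$, $(1+K)^{-1}$ exists and is uniformly bounded.} Indeed, $K=K_++K_-$, where the Volterra operators $K_\pm$ have uniformly bounded inverses $(1+K_\pm)^{-1}$. Since $a,b=-iz+O(1)$, one integration by parts in the kernel of $K_+K_-$ gives $\|K_+K_-\|\lesssim1/|z|$. It remains to write $1+K=(1+K_+)(1+K_-)-K_+K_-$.

(K2) \emph{Near a threshold, where $\alpha\in\{a,b\}$ vanishes, $K=K_1+\alpha^{-1}e\langle e',\cdot\rangle$ with $K_1,e,e'$ of class $C^1$ in $\alpha$.} We then replace $1+K$ by the bordered operator
\[
(u,\beta)\mapsto\big((1+K_1)u+\beta e,\ \alpha\beta-\langle e',u\rangle\big).
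\]
It is regular at $\alpha=0$, is Fredholm of index zero, and has determinant $\alpha\det(1+K)$. Its null vectors at $\alpha=0$ give outgoing solutions, as do those of $1+K$ elsewhere.

The next lemma supplies the invariant cones.

\begin{lemma}\label{lem:cone}
Let $Q_1=R^TR$ be a constant real $2\times2$ matrix, let $\varpi(x)\ge0$, and let $\by=(y_1,y_2)$ be a real solution of $\sigma_3\by''=-(Q_1+\varpi\operatorname{diag}(1,3))\by$. Put $X=(y_2',y_1',R\by)$ and $\mathcal K=\{X:X_0\ge|(X_1,X_2,X_3)|\}$. If $X\in\mathcal K$ and $y_2>|y_1|$ at one point, then both hold to the right of it, and $y_2-|y_1|$ is nondecreasing there. If also $\varpi>0$, then $y_2$ is unbounded.
\end{lemma}

\begin{proof}
We have $X'=\mathsf AX+\varpi(3y_2,-y_1,0,0)$, where $e^{x\mathsf A}$ preserves the form $[X]=y_2'^2-y_1'^2-|R\by|^2$, and hence the convex cone $\mathcal K$. By Duhamel's formula, $X$ stays in $\mathcal K$ as long as $y_2>|y_1|$. Conversely, $X\in\mathcal K$ gives $y_2'\ge|y_1'|$. If $\varpi>0$, then $X$ enters the interior of $\mathcal K$ and $[X]'=2\varpi(3y_2y_2'+y_1y_1')\ge0$. Thus $y_2'$ is eventually bounded below by a positive constant.
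\end{proof}

Now we prove Proposition \ref{prop:spec}.

\begin{proof}
By the symmetry $(z,f,g)\mapsto(-\bar z,\bar f,-\bar g)$ we may assume $\re z\ge0$. For $z=0$, \eqref{eq:fg} splits into two trace-free systems, whose decaying solutions are the multiples of $f=\phi'$ and $g=\phi$. For $z\ne0$, by Lemma \ref{lem:red} it suffices to show that \eqref{eq:w} has no nonzero outgoing solution. We do this for all $V=\mu s^2$ with $0<\mu\le1$.

\textbf{Step 1: $0<z\le1-\omega$.} Here $c_a,c_b>0$ and $a^2\ge0$. Multiply \eqref{eq:w} by $(c_b\bar w_a,c_a\bar w_b)$ and integrate; there are no boundary terms. We get $\bw=0$ provided that
\[
(\tfrac34-c_a)\big(b^2+(\tfrac34-c_b)V\big)>c_ac_bV,\qquad\text{that is,}\qquad d(1-d^2)>\tfrac34\omega V,
\]
where $d=\omega-z\in[2\omega-1,\omega]$. Since $V\le4(1-\omega)^2$ and $d(1-d^2)$ is concave, it suffices to check the endpoints. They require $\omega>7/11$ and $\omega>1/2$.

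\textbf{Step 2: $1-\omega<z\le1+\omega$.} Now $a=-ik_a$ with $k_a>0$, and $b\ge0$. For real $z$ the flux $\im(c_b\bar w_aw_a'+c_a\bar w_bw_b')$ is constant. If $z\neq2\omega$, comparing its limits at $\pm\infty$ gives $w_a\to0$. If $z=2\omega$, then $w_b''=(b^2+\frac34V)w_b$ forces $w_b=0$, and the scalar flux gives $w_a=0$. In the remaining cases, by the standard asymptotic theory \cite[Ch.~3]{CoL}, $\bw$ is a multiple of the real Jost solution with $e^{-bx}\bw\to(0,1)$ as $x\to-\infty$. We show that this solution is unbounded.

If $z<2\omega$, then $b^2\ge\kappa^2>V$, $c_a>\frac12$, $c_b>0$, and
\begin{align*}
w_a(x)&=\int_{-\infty}^x\frac{\sin k_a(x-y)}{k_a}\,V\big[(\tfrac34-c_a)w_a-c_aw_b\big]dy,\\
w_b(x)&=\int_{-\infty}^x(x-y)\big[b^2w_b+V\big((\tfrac34-c_b)w_b-c_bw_a\big)\big]dy .
\end{align*}
As long as $|w_a|\le w_b$, the first integrand is at most $(x-y)(2c_a-\frac14)Vw_b$ in modulus, and the second exceeds this quantity. Hence $|w_a|<w_b$ everywhere, and $w_b$ is convex and increasing.

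If $z>2\omega$, put $\gamma=z\sqrt{z^2-4\omega^2}$ and $\by=(\sqrt{z^2-4\omega^2}\,v_1,zv_2)$. Then
\[
\sigma_3\by''=-Q(x)\by,\qquad Q=\begin{pmatrix}2z^2-\kappa^2+V/4&-\gamma\\-\gamma&\kappa^2+3V/4\end{pmatrix},
\]
and
\begin{equation}\label{eq:E}
y_1'^2-y_2'^2+\by^TQ(\infty)\by=-16\omega^2z^2\big[c_b(w_a'^2-a^2w_a^2)+c_a(w_b'^2-b^2w_b^2)\big].
\end{equation}
As $\det Q(\infty)=-a^2b^2\ge0$, we may take $Q_1=Q(\infty)$ and $\varpi=V/4$ in Lemma \ref{lem:cone}. The free solution $\bw=e^{bx}(0,1)$ has $y_2>|y_1|$, and $X\in\mathcal K$ by \eqref{eq:E}. Apply the lemma with $V$ truncated to $x>-L$, and let $L\to\infty$. The Jost solution then has $X\in\mathcal K$ and $y_2>|y_1|$, so it is unbounded by the last part of the lemma.

\textbf{Step 3: $z>1+\omega$.} Now $a=-ik_a$ and $b=-ik_b$ with $k_a>k_b>0$, and $c_b<0$. Suppose that $\bw\ne0$ is outgoing. We may assume that it is even or odd. Write $\bw=(m_ae^{ik_ax},m_be^{ik_bx})+o(1)$ at $+\infty$. The flux vanishes at $x=0$, so $|c_b|k_a|m_a|^2=c_ak_b|m_b|^2\neq0$. The real and imaginary parts of $\bw$ are independent, so every real solution of the same parity equals $\re(\lambda\bw)$ for some $\lambda\in\mathbb C$. For such a solution let $\mathcal E=y_1'^2-y_2'^2+\by^TQ(x)\by$. Then $\mathcal E'=V'(y_1^2+3y_2^2)/4\le0$ for $x\ge0$, and by \eqref{eq:E},
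\[
\mathcal E(\infty)=16\omega^2z^2|\lambda|^2c_ak_b|m_b|^2(k_a-k_b)>0\qquad(\lambda\ne0).
\]
So $\mathcal E>0$ on $[0,\infty)$ for every nonzero real solution of this parity.

In the odd case this fails for $\by(0)=0$, $\by'(0)=(0,1)$. In the even case it forces $Q(0)$ to be positive definite. Since $\det Q(\infty)<0$, there is then $x_1>0$ at which $Q_1=Q(x_1)$ is singular and semidefinite. Its null vector $(\gamma,Q_{11}(x_1))$ satisfies $Q_{11}(x_1)>z^2>\gamma$. The even solution with this value at $x=0$ has $X(0)=0$. Lemma \ref{lem:cone} on $[0,x_1]$, with $\varpi=(V-V(x_1))/4$, gives $\mathcal E(x_1)\le0$, a contradiction.

\textbf{Step 4: $\im z>0$.} An outgoing solution now lies in $H^2$, and $v_1\neq0$ by \eqref{eq:red}. Normalize $\|v_1\|=1$ and eliminate $v_2$. This gives
\[
\mathsf c-2z^2+z^2(z^2-4\omega^2)\mathsf h=0,
\]
where $\mathsf c=\langle v_1,(-\p_x^2+\kappa^2-V/4)v_1\rangle>0$ and $\mathsf h=\langle v_1,(-\p_x^2+\kappa^2+3V/4)^{-1}v_1\rangle\in(0,\kappa^{-2}]$. Thus $z^2<0$ is impossible. If $\im z^2\ne0$, the imaginary part gives $\re z^2=2\omega^2+1/\mathsf h\ge1+\omega^2$.

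By (K1), all such $z$ lie in a fixed region $\mathcal O=\{\re z>0,\ \im z>0,\ \re z^2>1,\ |z|<L\}$. Let $\mu K(z)$ be the Birman--Schwinger operator of \eqref{eq:w}, and put $\Delta_\mu(z)=b\det(1+\mu K(z))$. By (K2), this function is continuous on $[0,1]\times\overline{\mathcal O}$, and it is analytic in $\mathcal O$. For $\mu>0$ it has no zero on $\p\mathcal O$, by Steps 2 and 3 and what was just shown. Hence its number of zeros in $\mathcal O$ does not depend on $\mu>0$. Uniformly on $\overline{\mathcal O}$,
\[
\Delta_\mu=b+\frac\mu2\cdot\frac{\omega+z}{4\omega}\int s^2dx+O(\mu|b|+\mu^2).
\]
For small $\mu$, a zero needs $b=O(\mu)$. There $\re b\ge0$ gives $\re\Delta_\mu>0$. So there are no zeros.
\end{proof}

\subsection{Local decay}
From now on $\omega$ lies in a small neighborhood of $\omega_0\in(7/11,1)$. Put $\varkappa=\sqrt{1-\omega_0^2}/20$ and $\chi=\operatorname{sech}\varkappa x$. The profiles and tangent vectors that we meet are $O(\chi^{10})$, together with their derivatives. Let $Z=t\p_x+x\p_t$ and
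\[
\|f\|_{Y_T}^2=\int\Big(1+\frac1{|k|+\langle T\rangle^{-1}}\Big)|\hat f(k)|^2dk .
\]
Let $\Gamma=\{(E,\alpha):E\in\R,\ E^2+\alpha^2=1,\ \re\alpha\ge0\}$, with arc length $d\mathsf s$. It consists of a semicircle and two hyperbolas, and $\langle E\rangle|dE|\lesssim|\alpha|\,d\mathsf s$ on it. For a source $H(t,x)$, which may be a measure in $t$, and for $T\ge2$, define
\[
\cT_\pm H=\iint_{\pm x>0}e^{iEt-\alpha|x|}H\,dx\,dt,\qquad
\|H\|_{\cS_T}^2=\sum_\pm\int_\Gamma\Big(1+\frac1{|\alpha|+T^{-1}}\Big)|\cT_\pm H|^2d\mathsf s .
\]
The Laplace transform is bounded from $L^2(0,\infty)$ to $L^2(0,\infty)$ and to $L^2(i\R)$. Hence $\|\cT_\pm H\|_{L^2(\Gamma)}\lesssim\|H\|_{L^1L^2}$, and
\begin{align}
\|H\|_{\cS_T}&\lesssim\|H\|_{L^1L^2}+\sqrt{\log T}\,\max_\pm\sup_\Gamma|\cT_\pm H|,\label{eq:S1}\\
\|H\|_{\cS_T}&\lesssim\|H\|_{L^1Y_T}\quad\text{if $H=0$ on one side of $x=0$},\label{eq:S2}\\
\Big\|\int e^{itD}H\,dt\Big\|_{Y_T}&\lesssim\|H\|_{\cS_T}.\label{eq:S3}
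\end{align}
For \eqref{eq:S2}, note that the Laplace transform times $(\alpha+T^{-1})^{-1/2}$ is still in the Hardy space of the right half-plane. Inequality \eqref{eq:S3} uses only the hyperbolas.

\begin{proposition}\label{prop:loc}
Let $T\ge2$, and let $\eta$ be a Schwartz solution on $[0,T]$ of
\begin{equation}\label{eq:lin}
i\p_t\eta=D\eta+N'(\Sigma_*)\eta-iP_{\Sigma_*}\eta+F+G,
\end{equation}
where $F=0$ for $|x|\le1$. Put $F_T=1_{[0,T]}F$ and
\begin{align*}
\cN_0&=\|\langle x\rangle^2\eta(0)\|_{H^{M+1}}+\|F\|_{L^1_TH^M}+\|F\|_{L^2_TH^M}+\|\chi^{-1}G\|_{L^2_TH^M},\\
\cN_1&=\|ZF_T\|_{\cS_T}+\|t\chi^{1/8}F\|_{L^2_TH^1}+\|t\chi^{-1}G\|_{L^2_TH^1}.
\end{align*}
Then $\|\chi\eta\|_{L^2_TH^M}\lesssim\cN_0$ and $\|t\chi\eta\|_{L^2_TH^1}\lesssim\cN_0\log T+\cN_1$.
\end{proposition}

\begin{proof}
In the variable $u$, the operator in \eqref{eq:lin} is $\tilde\cL=\cL-i\mathbf P=\cL_0+\tilde{\mathbf V}$, where $\mathbf P$ is the complexification of $P_\phi$. Call a bounded operator function of $z\in\R$ a \emph{multiplier} if its derivative is $O(1+|a|^{-1}+|b|^{-1})$.

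\textbf{Step 1.} \emph{The operator $\cR(z)=\chi(\tilde\cL-z)^{-1}\chi$ is bounded and continuous on $\im z\ge0$, and it is a multiplier on $\R$.} Let $u$ be an outgoing solution of $\tilde\cL u=zu$. Since $\mathbf P$ commutes with $\cL$, we have $(\cL-i-z)\mathbf Pu=0$. The spectrum of $\cL$ on the tangent space is real, because the linearized flow grows at most linearly there. So $\mathbf Pu=0$, and $u=0$ by Proposition \ref{prop:spec}.

The kernel of $(D-E)^{-1}$ is
\[
\frac1{2\alpha}\big(\sigma_3+E-\alpha\operatorname{sgn}(x-y)J\big)e^{-\alpha|x-y|}.
\]
With $R_0=(\cL_0-z)^{-1}$ we have $\cR=(1+\chi R_0\tilde{\mathbf V}\chi^{-1})^{-1}\chi R_0\chi$. On compact sets the claim follows from the Fredholm alternative. At a threshold we use (K2); the singular part of $\chi R_0\chi$ then enters the second component of the bordered system without the factor $\alpha^{-1}$. For large $|z|$ we use (K1), since $\|\chi R_0\mathbf P\chi^{-1}\|\lesssim1/|z|$. By continuity, all bounds are locally uniform in $\omega$.

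\textbf{Step 2.} Consider a source $f$ in one of the two blocks, with $E=z\pm\omega$ real and $\alpha=\alpha(E)$. Put $\ell_\pm=\int_{\pm x>0}e^{-\alpha|x|}f\,dx$. Choose a smooth function $\rho(E)$ equal to $1$ for $\re\alpha\le\varkappa/4$ and to $0$ for $\re\alpha\ge\varkappa/2$. Choose also $\xi\in C_c^\infty(0,1)$ with integral one, and let
\[
f^\sharp=\rho\sum_\pm\xi(\pm x)e^{\alpha|x|}\ell_\pm .
\]
Then
\[
\chi(\tilde\cL-z)^{-1}f=\cR\chi^{-1}f^\sharp+(1-\cR\chi^{-1}\tilde{\mathbf V}\chi^{-1})\,\chi R_0\big[(1-\rho)f+(\rho f-f^\sharp)\big].
\]
The kernel of $(1-\rho)R_0$ is $O(e^{-\varkappa|x-y|/4})$. The function $R_0(\rho f-f^\sharp)$ vanishes at $x=0$, so it is given by a Volterra integral from $0$ to $x$ whose kernel is $O(\langle x\rangle e^{\varkappa|x|/2})$. The $E$-derivatives of these kernels obey the same bounds up to polynomial factors. Hence $\chi(\tilde\cL-z)^{-1}f$ is a sum of multipliers applied to $\ell_\pm$ and to $\chi^{1/8}f$.

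\textbf{Step 3.} Subtracting $\zeta(2t)\eta(0)$, we may assume $\eta(0)=0$. The new source is supported in $t\le1$ and is split between $F$ and $G$ by $\zeta(x)$. By \eqref{eq:S1}, it adds at most $C\cN_0\log T$ to $\cN_1$. Cut the sources off at time $T$ and take the Laplace transform in time. By density and Step 1 we may take $z$ real. Then $\ell_\pm$ becomes $\cT_\pm F_T(E,\alpha(E))$, or its analogue for $\cC F_T$.

Step 2 and Plancherel's theorem give $\|\chi u\|_{L^2_TL^2}\lesssim\cN_0$. The same holds for $\tilde\cL^ju$ with $j\le M$, whose source is $\cL_0^jF$ plus a localized term. The first estimate follows by ellipticity.

For the second estimate we treat $u$ and $\tilde\cL u$. Since $F$ vanishes near $x=0$, we have $\cT_\pm\p_xF_T=\pm\alpha\cT_\pm F_T$. So the transforms of $\chi u$ and $\chi\tilde\cL u$ are sums of terms $K(z)\mathsf h(z)$, where $K$ is a multiplier and $\|\mathsf h\|_{L^2(dz)}\lesssim\cN_0$. Either $\|\mathsf h'\|_{L^2}\lesssim\cN_1$, or $\mathsf h=\langle E\rangle\ell_\pm$. In the latter case $\|\mathsf h\|_{L^2(d\mathsf s)}\lesssim\cN_0$, and we use
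\[
\p_Ee^{iEt\mp\alpha x}=\mp\frac i\alpha Ze^{iEt\mp\alpha x},\qquad\text{which gives}\qquad\p_E\ell_\pm=\pm\frac i\alpha\cT_\pm(ZF_T).
\]
In both cases $\|\mathsf h\|_\infty^2\lesssim\int|\mathsf h||\mathsf h'|\,dz\lesssim\cN_0(\cN_0+\cN_1)$.

Let $I$ be the set where $\min(|a|,|b|)<1/T$. Using $\langle E\rangle|dE|\lesssim|\alpha|\,d\mathsf s$, we obtain
\[
\|(K\mathsf h)'\|_{L^2(\R\setminus I)}+T^{1/2}\|(K\mathsf h)'\|_{L^1(I)}\lesssim\cN_0+\cN_1+\sqrt{\log T}\,\|\mathsf h\|_\infty\lesssim\cN_0\log T+\cN_1 .
\]
The left side controls the $L^2(0,T)$ norm of the inverse transform of $(K\mathsf h)'$. This proves the second estimate.
\end{proof}

\section{The nonlinear estimates}

Let $\theta>0$ be a sufficiently small absolute constant, and fix $M\ge1+4/\theta$. We write $t^{\lambda+}$ for $t^{\lambda+C\theta}$, where $C$ is an absolute constant.

\subsection{Modulation and the choice of frame}
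We shall work in the rest frame of the final wave, so we first control boosted data.

\begin{lemma}\label{lem:boost}
Let $w=\psi-e^{-i\omega_0t}\phi_{\omega_0}$. For $|\beta|\le1/2$ we have $\|\langle x\rangle^2w(\beta x,x)\|_{H^{M+1}}\lesssim\delta$. In particular $\psi^\beta(0)=\phi_{\omega_0,\beta}+O(\delta)$ in this norm.
\end{lemma}

\begin{proof}
By the equation, as long as it is at most one, the square of this norm is comparable to
\[
\mathsf e(\beta)=\sum_{j\le M+1}\int\langle x\rangle^4\,(\p_x^jw)^*(1+\beta\sigma_2)\p_x^jw\big|_{t=\beta x}\,dx .
\]
Differentiate in $\beta$, use the local charge identity for $\p_x^jw$, and integrate by parts. Each term from the weight has a factor $x\p_x\langle x\rangle^4\lesssim\langle x\rangle^4$. Each term from $N$ has one extra factor $x$, which is absorbed by the solitary wave or by a further factor $w$. So $|\mathsf e'|\lesssim\mathsf e+\mathsf e^2$.
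\end{proof}

By the implicit function theorem, a function $\psi$ that is $L^2$-close to the circle $\{e^{i\gamma}\phi_{\omega_0}\}$ has a unique decomposition
\[
\psi=\Sigma+\eta,\qquad\Sigma\in\mathcal M,\qquad P_\Sigma\eta=0,
\]
with $\eta$ small. Let $c[\psi]$ be the velocity of $\Sigma$. For a solution, $\mathbf r=\dot\Sigma+i(D\Sigma+N(\Sigma))$ is tangent to $\mathcal M$, and
\begin{equation}\label{eq:eta}
i\p_t\eta=D\eta+N(\eta)+S,\qquad S=N'(\Sigma)\eta+N_2-i\mathbf r,\qquad N_2=\tfrac12N''(\Sigma)(\eta,\eta).
\end{equation}
Differentiate $P_\Sigma\eta=0$ in time. The terms linear in $\eta$ cancel by the intertwining property of section 2.1, which leaves
\[
\mathbf r=dP_\Sigma[\mathbf r]\eta-P_\Sigma\,i\big(N_2+N(\eta)\big).
\]
If $\|\eta\|$ is small and $\|\eta\|_\infty\le1$, it follows that
\begin{equation}\label{eq:r}
|\mathbf r|\lesssim\min\big(\|\chi\eta\|^2,\ \|\eta\|_\infty\|\chi\eta\|\big),\qquad\|\chi^{-4}S\|_{H^j}\lesssim\|\chi\eta\|_{H^j}\quad(j\le M).
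\end{equation}
Put $\hat Z=Z+\frac12\sigma_2$ and
\[
W=t\p_x\eta-ix\big(D\eta+N(\eta)\big)+\tfrac12\sigma_2\eta=\hat Z\eta+ixS .
\]
Lorentz covariance gives $(i\p_t-D)\hat Z=(Z-\frac12\sigma_2)(i\p_t-D)$ and $(Z-\frac12\sigma_2)N(\eta)=N'(\eta)\hat Z\eta$. Therefore
\begin{equation}\label{eq:W}
i\p_tW=DW+N'(\eta)W+t\p_xS+S_1,\qquad\|\chi^{-2}S_1\|\lesssim\|\chi\eta\|_{H^1}.
\end{equation}

Let $\delta\le\delta_1\ll1$. Suppose that $|\beta|\le\delta_1$, that $\psi^\beta$ has the above decomposition on $[0,T_*]$, and that $c[\psi^\beta(T_*)]=0$. Let $\Sigma_*$ be the solitary wave that equals $\Sigma$ at time $T_*$. After a translation and an element of $SU(1,1)$, we have $\Sigma_*=e^{-i\omega t}\phi_\omega$. Let $d(t)$ be the distance between the parameters of $\Sigma(t)$ and of $\Sigma_*(t)$, and put
\begin{align*}
\mathcal X=\sup_{T\le T_*}\Big\{d(T)+\|\eta(T)\|&+\langle T\rangle^{-\theta/2}\big(\|\eta(T)\|_{H^M}+\|\chi\eta\|_{L^2_TH^M}\big)\\
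&+\langle T\rangle^{-\theta}\big(\|W(T)\|_{Y_T}+\|t\chi\eta\|_{L^2_TH^1}\big)\Big\}.
\end{align*}
We call $(T_*,\beta)$ \emph{admissible} if, in addition, $\mathcal X\le\delta_1$ and $\|\eta(t)\|_\infty\le\langle t\rangle^{-1/2}$ on $[0,T_*]$.

\begin{proposition}\label{prop:boot}
If $(T_*,\beta)$ is admissible, then $|\beta|+\mathcal X\lesssim\delta+\delta_1^2$. Moreover $\|\eta(t)\|_\infty\lesssim\delta_1\langle t\rangle^{-1/2}$ and $d(t)\lesssim\delta_1^2\langle t\rangle^{-1+2\theta}$ on $[0,T_*]$.
\end{proposition}

We assume admissibility until this proposition is proved. The time derivatives of the parameters of $\Sigma$ differ from those along \eqref{eq:sol} by $O(|\mathbf r|)$. Integrating backward from $T_*$, twice for phase and position, gives
\begin{equation}\label{eq:d}
d(t)\lesssim\int_t^{T_*}\langle t'\rangle\|\chi\eta\|^2dt'\lesssim\delta_1^2\langle t\rangle^{-1+2\theta}.
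\end{equation}
At $t=0$, Lemma \ref{lem:boost} shows that $\beta$, $\omega-\omega_0$ and the normalizing symmetries are $O(\delta+\delta_1^2)$. It also gives $\|\langle x\rangle^2\eta(0)\|_{H^{M+1}}\lesssim\delta$. On a bounded interval $[0,t_0]$, Gronwall's inequality bounds all the norms of $\eta$ and $W$ by $C\delta$. We fix $t_0$ large and consider $t\ge t_0$.

The energy identity for \eqref{eq:eta} gives $|\p_t\|\chi\eta\|^2|\lesssim\|\chi\eta\|^2$ and $\p_t\|x\eta\|\le\|\eta\|+\|xS\|$. Hence
\begin{equation}\label{eq:basic}
\|\chi\eta\|\lesssim\delta_1t^{-1+\theta},\qquad\|\chi\eta\|_{L^1_{T_*}H^1}\lesssim\delta_1,\qquad\|x\eta\|\lesssim\delta_1t .
\end{equation}

\subsection{Pointwise estimates}
Let $v=x/t$. The \emph{exterior} is the region $1-|v|\le2t^{-\theta}$, and the \emph{interior} is the region $1-|v|\ge t^{-\theta}$. For $|v|<1$ define $U$ and $q$ by
\[
\eta=\varrho^{-1/2}e^{-\vartheta\sigma_2/2}e^{-i\varrho\sigma_3}U,\qquad q=U^*\sigma_3U .
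\]
We regard $U$ as a function of $\tau=\log t$ and $v$. Thus $\p_\tau=\varrho\p_\varrho$ and $Z=\p_\vartheta=v\p_\tau+(1-v^2)\p_v$.

\begin{lemma}\label{lem:pt}
{\rm(i)} In the exterior, $\|\eta\|_{L^\infty}\lesssim\delta_1t^{-1+}$ and $\|\eta\|_{L^2}\lesssim\delta_1t^{-1/2+}$.

{\rm(ii)} $\|\p_\tau U\|_{L^2_v}+\|(1-v^2)\p_vU\|_{L^2_v}\lesssim\delta_1t^\theta$.

{\rm(iii)} In the interior, $|U|\lesssim\delta_1(1-|v|)^{1/(7\theta)}$, and for $t\le t'\le2t$,
\begin{equation}\label{eq:ode}
U(t',v)=e^{iq(t,v)\sigma_3\log(t'/t)}U(t,v)+O(\delta_1t^{-1/7}).
\end{equation}

{\rm(iv)} For $|v|\le\frac12$ we have $|U|\lesssim\delta_1t^\theta(|v|+t^{-1/3})$. If also $|v|\ge t^{-1/4}$, then $|U|^2\lesssim\delta_1^2|v|$.

In particular, $\|\eta\|_\infty\lesssim\delta_1t^{-1/2}$.
\end{lemma}

\begin{proof}
(i) Let $f=e^{itD}\eta$. Then $W+ixN(\eta)=e^{-itD}(-ixD+\frac12\sigma_2)f$, so $\|xf\|\lesssim\delta_1t^\theta$ by \eqref{eq:basic}. The frequencies $|k|\ge t^{\theta/4}$ contribute $O(\delta_1t^{-1+})$ in $H^1$, by the choice of $M$. For $|k|\le2t^{\theta/4}$, the phases $kx\pm t\langle k\rangle$ have derivative at least of order $|x|t^{-\theta/2}$ in the exterior. One integration by parts bounds this part pointwise by $\delta_1t^{0+}/|x|$.

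(ii) We have $\p_t-\sigma_2\p_x=e^{\vartheta\sigma_2}(\p_\varrho-\varrho^{-1}\sigma_2\p_\vartheta)$. So \eqref{eq:eta} becomes
\begin{equation}\label{eq:U}
\p_\tau U=iq\sigma_3U+e^{2i\varrho\sigma_3}\sigma_2\p_\vartheta U+\tilde S,\qquad\p_\vartheta U=\varrho^{1/2}e^{i\varrho\sigma_3}e^{\vartheta\sigma_2/2}\hat Z\eta,
\end{equation}
with $|\tilde S|\lesssim t^{3/2}|S|$. Since $|\varrho^{1/2}e^{\vartheta\sigma_2/2}|\le\sqrt{2t}$, we have $|U|\le\sqrt2$. By \eqref{eq:basic}, the functions $U$, $\p_\vartheta U$ and $\tilde S$ are $O(\delta_1t^\theta)$ in $L^2_v$, and $\|\tilde S\|_{L^1_v}\lesssim\delta_1t^{-1/2+\theta}$. This gives (ii).

(iii) By (ii), near the interior $U$ is bounded in $C^{1/2}$, jointly in $(\tau,v)$, by $\delta_1t^{0+}$. Mollify \eqref{eq:U} in $(\log\varrho,\vartheta)$ at the scale $h=t^{-1/3}$, with a kernel that uses only earlier times. There are three errors.
\begin{itemize}
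\item Replacing $U$ by its mollification costs $\delta_1h^{1/2}t^{0+}$.
\item The term $\tilde S$ costs $\delta_1h^{-1}t^{-1/2+}$.
\item In the oscillating term, move $\p_\vartheta$ onto the kernel and integrate by parts once in $\log\varrho$. This costs $\delta_1h^{-2}t^{-1+}$.
\end{itemize}
So the mollified function solves $\p_\tau U=iq\sigma_3U$ up to an error $O(\delta_1t^{-1/6+})$, which proves \eqref{eq:ode}. A ray enters the interior at the time $t_v=\max(t_0,(1-|v|)^{-1/\theta})$, where $|U|\lesssim\delta_1t_v^{-1/2+}$ by (i). Summing \eqref{eq:ode} dyadically gives $|U|\lesssim\delta_1t_v^{-1/7}$.

(iv) Let $t^{-1/3}\le\mu\le\frac12$ and $|v|\le\mu$. By \eqref{eq:basic} there is $x_0\in[-1,1]$ at which $|U|\lesssim\delta_1t^{-1/2+\theta}$. Integrate $(1-v^2)\p_vU=\p_\vartheta U-v\p_\tau U$ and use \eqref{eq:U}:
\[
U(t,v)-U(t,x_0/t)=t^{-1/2}\int_{x_0}^{vt}e^{i\varrho\sigma_3}W\,dx+O(\delta_1t^\theta\mu^{3/2}).
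\]
On this interval $|\p_x\varrho|\lesssim\mu$. Write the factor multiplying $W$ as $\varphi_1+\varphi_2$, where $\varphi_1$ is cut off smoothly within distance $1/\mu$ of the endpoints. Then $\|\varphi_1\|^2\lesssim\mu t$, $\|\varphi_1'\|^2\lesssim\mu^3t$ and $\|\varphi_2\|^2\lesssim1/\mu\le\mu^2t$. So both have norm $O(\mu t^{1/2})$ in the dual of $Y_t$, and the first bound follows. It implies the second for $t\le|v|^{-7}$. For later times, sum \eqref{eq:ode} starting from $t=|v|^{-7}$.
\end{proof}

\subsection{The cubic term near the thresholds}
Put $F=(1-\zeta(x))N(\eta)$.

\begin{lemma}\label{lem:key}
For $t_0\le T\le T_*$,
\[
\|1_{[0,T]}N'(\eta)W\|_{\cS_T}+\|ZF_T\|_{\cS_T}\lesssim\delta_1^3T^\theta .
\]
\end{lemma}

\begin{proof}
Call a source \emph{negligible} if it is $O(\delta_1^3)$ in $L^1_T(L^1\cap L^2)$. By \eqref{eq:S1} it contributes $O(\delta_1^3\sqrt{\log T})$. Times $t\le t_0$ are negligible. So is the exterior part of $N'(\eta)W$, which is $O(\delta_1^3t^{-3/2+})$ in $L^1\cap L^2$ by Lemma \ref{lem:pt}(i). So is its part in $|v|\le2t^{-1/4}$, which is $O(\delta_1^3t^{-9/8+})$ by Lemma \ref{lem:pt}(iv).

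By symmetry we consider only $x>0$. Multiply by $(1-\zeta(t^{1/4}v))(1-\zeta(t^\theta(1-v)))$ and insert the definition of $U$. What remains is
\[
t^{-1}\sum_{n=0,\pm2}e^{in\varrho}B_n(t,v)\mathbf W,\qquad\mathbf W=(W,\cC W).
\]
Each $B_n$ is the cutoff times a quadratic form in $(U,\overline U)$, whose coefficients are smooth in $v$ with at most power growth as $v\to1$. By Lemma \ref{lem:pt}(iii), $\|B_n\|_\infty\lesssim\delta_1^2$.

\textbf{Step 1: $n=0$.} The matrix $B_0$ involves only $|U_1|^2$, $|U_2|^2$, $U_1U_2$ and $\overline{U_1U_2}$. The rotation in \eqref{eq:ode} preserves these. Where the cutoffs at times $t$ and $t'\in[t,2t]$ differ, we have $|U|\lesssim\delta_1t^{-1/7}$. Hence
\[
\|B_0(t')-B_0(t)\|_{L^2_v}\lesssim\delta_1^2t^{-1/7+},\qquad\|B_0(t)\|_{H^1_v}\lesssim\delta_1^2t^{0+}.
\]
Interpolation and dyadic summation give $\|B_0\|_{H^{3/4}_v}\lesssim\delta_1^2$, uniformly in time.

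Now $\|f\|_{Y_t}$ is comparable to $\|f\|+t\|f(t\,\cdot)\|_{H^{-1/2}}$, and multiplication by $H^{3/4}(\R)$ is bounded on $H^{-1/2}(\R)$. Thus $\|B_0\mathbf W\|_{Y_t}\lesssim\delta_1^3t^\theta$. If $f$ is supported in $|x|\le t$, pairing it with $e^{ikx}\zeta(x/t)$ gives $|\hat f(k)|\lesssim\|f\|_{Y_t}$ for $|k|\le1/t$. Therefore $\|f\|_{Y_T}\lesssim\sqrt{\log(2T/t)}\,\|f\|_{Y_t}$. By \eqref{eq:S2}, the contribution is at most
\[
C\delta_1^3\int_1^Tt^{\theta-1}\sqrt{\log(2T/t)}\,dt\lesssim\delta_1^3T^\theta .
\]

\textbf{Step 2: $n=\pm2$.} The part of $\Gamma$ where $|\alpha|\ge1/64$ is controlled by the $L^1L^2$ norm, which is $O(\delta_1^3T^\theta)$. Divide the rest into $O(\log T)$ dyadic blocks on which $|\alpha|\le\lambda\le1/64$ and $|\alpha|+1/T\sim\lambda$.

By Lemma \ref{lem:pt}(iv), $|\zeta(v/8\lambda)B_n|\lesssim\delta_1^2\lambda$. This piece contributes $\lambda^{1/2}\delta_1^3T^\theta$ on the block, which is summable in $\lambda$. For the other piece $\tilde B=(1-\zeta(v/8\lambda))B_n$ we claim that
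\begin{equation}\label{eq:nf}
\Big|\iint e^{i\Theta}\,t^{-1}\tilde B\,\mathbf W\,dx\,dt\Big|\lesssim\delta_1^3,\qquad\Theta=Et+i\alpha x+n\varrho .
\end{equation}
Then all blocks together contribute $O(\delta_1^3\sqrt{\log T})$.

Since $\cC W$ satisfies an equation of the same form as $W$, it suffices to treat $W$. The matrix $\Lambda=\Theta_t-\Theta_x\sigma_2-\sigma_3$ depends only on $v$, and
\[
\det\Lambda=\Theta_t^2-\Theta_x^2-1=4\big[1\pm(E\cosh\vartheta+i\alpha\sinh\vartheta)\big].
\]
On the support of $\tilde B$ we have $|\alpha|\le v/8$ and $||E|-1|\le|\alpha|^2$, so $|\det\Lambda|\ge v^2$. Hence $|\Lambda^{-1}|+v|\p_v\Lambda^{-1}|\lesssim v^{-2}t^{0+}$. Put $\mathsf b=t^{-1}\tilde B\Lambda^{-1}$. Integration by parts gives
\[
\iint e^{i\Theta}t^{-1}\tilde BW=\iint e^{i\Theta}\big[\mathsf b\,(i\p_t-D)W+(i\mathsf b_t-\mathsf b_xJ)W\big]-i\Big[\int e^{i\Theta}\mathsf bW\,dx\Big]_{t_0}^T .
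\]
On the support, $v\ge t^{-1/4}$ and $|U|\lesssim\delta_1vt^{0+}$. Together with Lemma \ref{lem:pt}(ii), this gives
\[
\|\mathsf b\|_{L^2_x}\lesssim\delta_1^2t^{-1/2+},\qquad\|\nabla_{t,x}\mathsf b\|_{L^2_x}\lesssim\delta_1^2t^{-5/4+}.
\]
In \eqref{eq:W} we have $\|N'(\eta)W\|\lesssim\delta_1^3t^{-1+}$, and the other sources are exponentially small for $x\ge t^{3/4}$. Since $|e^{i\Theta}|\le1$, \eqref{eq:nf} follows. This proves the first estimate.

\textbf{Step 3: the term $ZF_T$.} With $\mathbf d_t$ denoting the Dirac mass at time $t$,
\[
ZF_T=1_{[0,T]}\big[(1-\zeta)\big(N'(\eta)(W-ixS)+\tfrac12\sigma_2N(\eta)\big)-t\zeta'N(\eta)\big]+xF(0)\mathbf d_0-xF(T)\mathbf d_T .
\]
The terms containing $\zeta$, $\zeta'$ or $S$, and the term at $t=0$, are negligible. We have $\|x^jN(\eta)\|\lesssim\delta_1^3t^{j-1}$ for $j=0,1$. So by \eqref{eq:S1} it remains to prove, uniformly for $\re\alpha\ge0$, that
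\[
\Big|\int_0^\infty e^{-\alpha x}x^jN(\eta)\,dx\Big|\lesssim\delta_1^3t^{j-1+\theta/2},\qquad j=0,1 .
\]
The exterior contributes $O(\delta_1^3t^{j-3/2+})$. The smoothly cut off interior part of $x^jN(\eta)$ has the form $t^{j-3/2}\sum_\pm e^{\pm it\sqrt{1-v^2}}\mathsf h_\pm(v)$. By Lemma \ref{lem:pt}(ii) and (iii), $\|\mathsf h_\pm\|\lesssim\delta_1^3$ and $\|\mathsf h_\pm'\|\lesssim\delta_1^3t^\theta$, so $\|\hat{\mathsf h}_\pm\|_{L^1}\lesssim\delta_1^3t^{\theta/2}$. Van der Corput's lemma gives
\[
\Big|\int_0^1e^{\pm it\sqrt{1-v^2}+ikv-\alpha tv}\,dv\Big|\lesssim t^{-1/2}
\]
uniformly in $k\in\R$. The bound follows by Fourier inversion.
\end{proof}

\subsection{Closing the estimates}
We first prove Proposition \ref{prop:boot}.

\begin{proof}
The bounds on $\beta$, $d$ and $\|\eta\|_\infty$ were proved above. Put $\delta_2=\delta+\delta_1^2$. Equation \eqref{eq:eta} has the form \eqref{eq:lin} with
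\[
G=\big(N'(\Sigma)-N'(\Sigma_*)\big)\eta+i(P_{\Sigma_*}-P_\Sigma)\eta+N_2-i\mathbf r+\zeta N(\eta).
\]
By \eqref{eq:r}, \eqref{eq:d} and the product estimates in Sobolev spaces,
\[
\|\chi^{-1}G\|_{H^j}\lesssim\delta_1\|\chi\eta\|_{H^j}\quad(j\le M),\qquad\|F\|_{H^M}\lesssim\delta_1^3\langle t\rangle^{-1+\theta/2}.
\]
So $\cN_0\lesssim\delta_2T^{\theta/2}$. By Lemma \ref{lem:pt}(iv), $|\eta|^2\lesssim\delta_1^2t^{-5/3+}$ for $|x|\le t^{2/3}$. Hence $\|t\chi^{1/8}F\|_{H^1}\lesssim\delta_1^3t^{-2/3+}$, and Lemma \ref{lem:key} gives $\cN_1\lesssim\delta_2T^\theta$. Proposition \ref{prop:loc} now yields
\[
\|\chi\eta\|_{L^2_TH^M}\lesssim\delta_2T^{\theta/2},\qquad\|t\chi\eta\|_{L^2_TH^1}\lesssim\delta_2T^\theta,\qquad\text{hence}\qquad\|\chi\eta\|_{L^1_TH^1}\lesssim\delta_2 .
\]
The energy inequalities
\[
\p_t\|\eta\|\le\|S\|,\qquad\p_t\|\eta\|_{H^M}^2\lesssim\|\eta\|_\infty^2\|\eta\|_{H^M}^2+\|\chi\eta\|_{H^M}^2
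\]
give the required bounds on $\|\eta\|$ and $\|\eta\|_{H^M}$.

Finally, apply Duhamel's formula to \eqref{eq:W}. The data and $S_1$ contribute $O(\delta_2\sqrt{\log T})$ in $Y_T$. The cubic term is bounded by \eqref{eq:S3} and Lemma \ref{lem:key}. Let $\mathcal F(E,k)$ be the space-time Fourier transform of $1_{[0,T]}tS$. The squared contribution of $t\p_xS$ is at most a constant times
\[
\sum_\pm\int(k^2+|k|)\,|\mathcal F(\pm\langle k\rangle,k)|^2dk\lesssim\int\sup_k\,\langle k\rangle^2|\mathcal F(E,k)|^2dE\lesssim\|t\chi^{-1}S\|_{L^2_TH^1}^2\lesssim\delta_2^2T^{2\theta}.
\]
Thus $\mathcal X\lesssim\delta_2$.
\end{proof}

Now we prove Theorem \ref{thm:main}.

\begin{proof}
Take $\delta_1=K\delta$ with $K$ large and $\delta$ small. Then Proposition \ref{prop:boot} improves every inequality in the definition of admissibility. By Lemma \ref{lem:boost}, $c[\psi^\beta(0)]=\beta+O(\delta)$. So some pair $(0,\beta)$ with $\beta=O(\delta)$ is admissible.

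To continue it, note that $\p_\beta\psi^\beta=-(1-\beta^2)^{-1}\hat Z\psi^\beta$. The functional $c$ is translation invariant, so its differential $dc$ annihilates the part $t\p_x\psi^\beta$ of $\hat Z\psi^\beta$. With $\varphi=\psi^\beta(T_*)$, this leaves
\[
\p_\beta\,c[\psi^\beta(T_*)]=-(1-\beta^2)^{-1}dc[\varphi]\Big(-ix\big(D\varphi+N(\varphi)\big)+\tfrac12\sigma_2\varphi\Big).
\]
Here $dc[\varphi]$ is the pairing with a smooth, exponentially decaying function that depends smoothly on $\varphi\in L^2$. The right side equals $1$ when $\beta=0$ and $\varphi=e^{i\gamma}\phi_{\omega_0}$. So it equals $1+O(\delta_1)$ at every admissible pair. Likewise $\p_{T_*}c[\psi^\beta(T_*)]$ is bounded. By the implicit function theorem and continuity, there is a Lipschitz curve $\beta(T_*)$ of admissible pairs for all $T_*\ge0$.

Choose a sequence $T_*\to\infty$ along which $\beta$, $\omega$ and the normalizing symmetries converge. In the limiting frame the estimates hold for all $t\ge0$. By \eqref{eq:d},
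\[
|\psi-e^{-i\omega t}\phi_\omega|\lesssim\delta\langle t\rangle^{-1/2}
\]
in that frame. Summing \eqref{eq:ode} shows that $q$ converges along each ray to a limit $q_+$, and then that $e^{-iq_+\sigma_3\log\varrho}U$ converges to a limit $U_+$. Both convergences have the rate $t^{-1/7}$. This gives \eqref{eq:scat}.

Undoing the symmetries defines $\Sigma_+$. For $|x|\le2t$ the times in the two frames are comparable, so $|\psi-\Sigma_+|\lesssim\delta\langle t\rangle^{-1/2}$ there. For $|x|\ge2t$, Lemma \ref{lem:boost} gives $|\psi-\Sigma_+|\lesssim\delta\langle x\rangle^{-2}$. These two bounds imply \eqref{eq:main}.
\end{proof}

\section{Conclusion}
We proved that the solitary waves of the one-dimensional cubic NLDE with Soler nonlinearity are asymptotically stable for $7/11<\omega<1$, under small, smooth, localized perturbations without symmetry. We also found the leading term of the radiation. In this range, an instability seen in a simulation of sufficiently small perturbations of this kind must come from the discretization or from the truncation of the domain.

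The bound $7/11$ is used only in Step 1 of the proof of Proposition \ref{prop:spec}, and we do not claim that it is optimal. For small $\omega$ the computations of \cite{BeC} show additional eigenvalues in the spectral gap, and our method does not treat these. Estimates uniform in $\eps$, and an analogue of Theorem \ref{thm:main} for the splitting schemes themselves, also remain open.

\end{document}
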